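# Asymptotic normality of minimum Kantorovich distance estimators in dimension three and higher

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the estimator that fits a parametric model to a sample of size $n$ by minimizing the Wasserstein distance $W_1$ to the empirical measure. Its limit law is known on the real line. In dimension $d\ge3$ the criterion is of order $n^{-1/d}$, and Bernton, Jacob, Gerber and Robert asked whether the parametric rate survives. We prove that it does in every dimension $d\geq 3$, for smooth well-specified models on the cube or the torus. The estimator is asymptotically normal at rate $\sqrt n$ around the minimizer of the expected criterion. This center is within $o(n^{-1/d})$ of the true parameter, and equals it in symmetric models. The influence function solves an explicit elliptic equation, whose coefficient is the density raised to the power $1-1/d$. The proof rests on a strong convexity property of the dual problem, a tail bound for the size of the transport cells, and the homogenization of the dual Hessian.

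## 1 Introduction

### 1.1 Motivations

Let $X_1,\dots,X_n$ be iid observations in dimension $d$, with empirical measure $P_n$. Assume that their law $P=P_{\theta_0}$ belongs to a parametric family $(P_\theta)_{\theta\in\Theta}$. The minimum Kantorovich distance estimator [5] is
$$
\hat\theta_n\in\operatorname*{arg\,min}_{\theta\in\Theta}M_n(\theta),\qquad M_n(\theta)=W_1(P_n,P_\theta)=\max_{\operatorname{Lip}(F)\le1}\int F\,d(P_n-P_\theta). \tag{1.1}
$$
This is also the problem that a Wasserstein GAN [3] is designed to approximate.

For $d\ge3$ and a continuous model, $M_n(\theta_0)$ is of order $n^{-1/d}$, so the triangle inequality only gives $\hat\theta_n-\theta_0=O_{\mathbb P}(n^{-1/d})$. The classical theory of minimum distance estimation [23] does not apply, because the Lipschitz functions do not form a Donsker class.

Bernton, Jacob, Gerber and Robert [7, Section 2.1.3] leave the multivariate case open and ask whether the rate $\sqrt n$ can still hold. Arguing from results on the quadratic cost, they suggest that a minimum Wasserstein estimator fluctuates at scale $n^{-1/2}$ around the minimizer of the expected criterion, with a bias that could be of order $n^{-1/d}$. This paper answers their question for $W_1$.

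### 1.2 Related works

#### 1.2.1 Minimum Wasserstein estimators

Consistency of (1.1) is proved in [5, 7]. For $d=1$, where $W_1$ is the $L^1$ distance between distribution functions, the limit law is obtained in [6, 7]. It is the law of an $L^1$ projection of a Gaussian process. Multivariate limit laws are available when the distance is sliced [22] or smoothed [15], which restores the rate $n^{-1/2}$ for the criterion.

For the unregularized quadratic cost, multivariate projection estimators are studied in [14] under additional hypotheses on the empirical transport problem. Limit theorems for empirical Brenier potentials and their functionals appear in [17]. We know of no limit law, and no rate faster than $n^{-1/d}$, for (1.1) in general continuous models with $d\ge3$.

#### 1.2.2 Linearization of the random matching problem

Caracciolo, Lucibello, Parisi and Sicuro [9] proposed to approximate the quadratic matching cost by a squared $H^{-1}$ norm. Rigorous versions are now known for the mean [2], the displacement [16], and the fluctuations of the cost on the torus [12].

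For other exponents and $d\geq3$, the same ansatz with an unknown prefactor is conjectured in [9]. Here the cost function has no nondegenerate Hessian at the origin, so the quadratic form has to emerge by averaging over the microscopic matching. The optimal stationary transport to a Poisson process, which describes this microscopic scale, was constructed in [19]. A large-scale regularity theory for power costs is developed in [18].

### 1.3 Contributions

#### 1.3.1 Limit law of the estimator

Our main result, Theorem 2.1, shows that $\hat\theta_n$ is asymptotically linear at rate $\sqrt n$ for every $d\ge3$. To first order it behaves like a least squares estimator in a weighted $H^{-1}$ norm. The unknown prefactor of this norm cancels, so the covariance is explicit.

#### 1.3.2 Strong convexity and stability of the potential

We bound from below the Hessian of the semi-discrete dual problem, uniformly in the positions of the observations. As in [20], where smooth costs are treated, the bound comes from an isoperimetric inequality.

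It controls the effect of replacing one observation. This use of strong convexity is classical in learning theory [24], and was applied to entropic transport costs in [8]. We combine it with the Efron–Stein linearization of [10].

#### 1.3.3 Size of the cells and homogenization

For the distance cost, monotonicity of the optimal plan does not rule out long transport rays. We prove that their length has a stretched exponential tail at scale $n^{-1/d}$. The proof goes down through the scales, as in quantitative homogenization [4], and compares the potential with its translates by a De Giorgi iteration.

We then identify the limit of the Hessian by local weak convergence, in the manner of [1].

### 1.4 Organization of the paper

Section 2 states the main result. Section 3 presents three properties of the empirical potential and deduces the main result from them. Section 4 discusses the remaining questions. The three properties are proved in Appendices A, B and C.

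## 2 Asymptotic normality of the estimator

Throughout, $d\ge3$, and $\Omega$ is either the cube $[0,1]^d$ with the Euclidean distance or the flat torus $\mathbb R^d/\mathbb Z^d$. The set $\Theta\subset\mathbb R^k$ is compact, and $\theta_0$ lies in its interior.

**Assumption 2.1.**

1. The map $\theta\mapsto P_\theta$ is weakly continuous on $\Theta$, and $P_\theta\ne P$ for $\theta\ne\theta_0$.
2. Near $\theta_0$, the law $P_\theta$ has a density $p_\theta$, and $\theta\mapsto p_\theta$ is of class $C^2$ with values in $C(\Omega)$. The density $p=p_{\theta_0}$ is Lipschitz and positive on $\Omega$.
3. Writing $\dot p_\theta=\nabla_\theta p_\theta$, the $k$ components of $\dot p=\dot p_{\theta_0}$ are linearly independent.

For $h\in C(\Omega)$ with zero integral, let $\Phi[h]$ be the weak solution with zero integral of
$$
-\operatorname{div}\big(p^{1-1/d}\,\nabla\Phi[h]\big)=h, \tag{2.1}
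$$
with Neumann boundary conditions on the cube. It is of class $C^1$ by elliptic regularity, applied after reflection in the case of the cube. Set $\Phi=\Phi[\dot p]$ componentwise, and
$$
H=\int_\Omega\Phi\,\dot p^{\,T},\qquad \Sigma=H^{-1}\operatorname{Cov}_P(\Phi)\,H^{-1}.
$$
Both matrices are symmetric and positive definite.

**Theorem 2.1.** *Under Assumption 2.1, for $n$ large, the function $\theta\mapsto\mathbb EM_n(\theta)$ has a unique minimizer $\theta_n$, and $\theta_n-\theta_0=o(n^{-1/d})$. Every measurable solution of (1.1) satisfies*
$$
\sqrt n\,(\hat\theta_n-\theta_n)=H^{-1}\sqrt n\int\Phi\,d(P_n-P)+o_{\mathbb P}(1).
$$
*In particular, $\sqrt n(\hat\theta_n-\theta_n)$ converges in law to $\mathcal N(0,\Sigma)$.*

**Corollary 2.2.** *Under Assumption 2.1, suppose in addition that one of the following holds:*

*(a) some isometry of $\Omega$ maps $P_{\theta_0+u}$ to $P_{\theta_0-u}$ for all small $u$;*

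*(b) $\Omega$ is the torus and $P$ is uniform.*

*Then $\theta_n=\theta_0$ for $n$ large, and $\sqrt n(\hat\theta_n-\theta_0)$ converges in law to $\mathcal N(0,\Sigma)$.*

Case (a) covers location models on the torus generated by an even, positive $C^2$ density with no nontrivial period. In case (b), if the components of $\dot p$ are eigenfunctions of the Laplacian, then $\Sigma$ is the inverse Fisher information.

**Remark 2.1.** The theorem also gives confidence regions without symmetry. The center $\theta_n(\vartheta)$ and the matrix $\Sigma(\vartheta)$ associated with a hypothesized true value $\vartheta$ depend only on the model. Hence the set of $\vartheta$ such that
$$
n(\hat\theta_n-\theta_n(\vartheta))^T\Sigma(\vartheta)^{-1}(\hat\theta_n-\theta_n(\vartheta))\le\chi^2_{k,1-\alpha}
$$
contains $\theta_0$ with probability tending to $1-\alpha$.

## 3 Stability of the empirical potential

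In what follows $n$ is large. The constants $c,C>0$ depend only on $d$ and the model, unless stated otherwise. We write $B_R=B(0,R)$.

### 3.1 Transport cells and conductances

Set $L=n^{1/d}$ and $\Omega_L=[0,L]^d$. For the torus, let $\Gamma$ be the group of translations by $L\mathbb Z^d$. For the cube, let $\Gamma$ be generated by the reflections in the faces of $\Omega_L$. We identify functions and measures on $L\Omega$ with their $\Gamma$-invariant extensions to $\mathbb R^d$. This preserves Lipschitz constants.

Let $X_0$ be one more independent observation. For $\theta$ near $\theta_0$ and $t\in[0,1]$, consider the invariant extension of
$$
\nu_{\theta,t}=t\,\delta_{LX_0}+(1-t)\,\delta_{LX_1}+\sum_{i=2}^n\delta_{LX_i}-p_\theta(x/L)\,dx .
$$
We write it as $\nu=\sum_im_i\delta_{x_i}-\rho\,dx$, omitting sites of mass zero. We have $c\le\rho\le C$, and we denote the smallest mass by $m_*$.

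A *potential* is a maximizer $f$ of $\int_{\Omega_L}f\,d\nu$ among invariant 1-Lipschitz functions. Its weights and cells are
$$
w_i=f(x_i),\qquad A_i=\{x\in\mathbb R^d:f(x)=w_i-|x-x_i|\}.
$$
By Kantorovich duality the cells cover $\mathbb R^d$, so that $f=\max_i(w_i-|\cdot-x_i|)$. Two cells meet inside a sheet of a hyperboloid, a hyperplane or a half-line, which is a null set. Hence the map $T$ equal to $x_i$ on $A_i$ is the optimal transport, and $\int_{A_i}\rho=m_i$.

Moreover $|w_i-w_j|<|x_i-x_j|$, since otherwise one of the two cells would lie in a half-line. Each cell is star-shaped around its site, and we call $\max_{x\in A_i}|x-x_i|$ its radius.

Let $\mathbf n_i(x)=(x-x_i)/|x-x_i|$, and let $dS$ be the surface measure. For $i\neq j$, define the measure $\mathsf a_{ij}$ and the conductance $a_{ij}$ by
$$
\mathsf a_{ij}=\frac{\rho}{|\mathbf n_i-\mathbf n_j|}\,\mathbf 1_{A_i\cap A_j}\,dS,\qquad a_{ij}=\mathsf a_{ij}(\mathbb R^d).
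$$
We set
$$
(\mathcal Lu)_i=\sum_ja_{ij}(u_i-u_j),\qquad \alpha_i=\sum_ja_{ij}|x_i-x_j|^2 .
$$
A function $u$ on the sites is identified with the piecewise constant function $u\circ T$. For invariant $u$ and $v$, let
$$
\mathcal E(u,v)=\sum_{x_i\in\Omega_L}v_i(\mathcal Lu)_i=\frac12\sum_{x_i\in\Omega_L}\sum_ja_{ij}(u_i-u_j)(v_i-v_j),\qquad\mathcal E(u)=\mathcal E(u,u).
$$
Finally, for $h\in C(\Omega)$ with zero integral, define a function $U[h]$ on $\Omega$ by
$$
U[h](y)=\frac{u(Ly)}L,\qquad (\mathcal Lu)_i=\frac1L\int_{A_i}h(x/L)\,dx, \tag{3.1}
$$
where $u$ is invariant with zero integral over $\Omega_L$.

### 3.2 Three properties of the potential

The first property is deterministic. Its part (b) is the strong convexity estimate.

**Proposition 3.1.**

*(a) The potential is unique up to a constant. Modulo constants, the weights are $C^1$ functions of $\theta$ and of $t\in(0,1)$, with $(\mathcal L\dot w)_i=\dot m_i-\int_{A_i}\dot\rho$.*

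*(b) Let $v\ge0$ be an invariant function on the sites such that $V=|\{v>0\}\cap\Omega_L|\le L^d/2$. Then*
$$
\Big(\int_{\Omega_L}v\Big)^2\le C\,m_*^{-1/d}\,V^{1+2/d}\,\mathcal E(v).
$$

*(c) The function $U[h]$ is well defined, and $\|U[h]\|_\infty\le Cm_*^{-1/d}\|h\|_\infty$.*

*(d) If $A_i$ and all the cells touching it have radius at most $R$, then $\alpha_i\le CR^{d+2}/m_*$.*

The second property says that the potential has a small slope at all large scales.

**Theorem 3.2.** *There are constants $\tau_0,a>0$, a sequence $\delta_n\to0$, and random variables $r_*(z)\ge12d$, $z\in\mathbb Z^d$, such that*
$$
\mathbb P(r_*(z)>r)\le C\exp(-r^a)
$$
*and the following holds. Simultaneously for all $t\in[0,1]$, all $\theta$ with $\tau:=L|\theta-\theta_0|\le\tau_0$, and all $r\ge r_*(z)$, the potential of $\nu_{\theta,t}$ satisfies*
$$
|f(x)-f(y)|\le r\min\Big\{\frac12,\ C(r^{-a}+\tau^a+\delta_n)\Big\}\qquad\text{for }x,y\in B(z,r^2),\ |x-y|\le r .
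$$

Since $f$ has slope one on each segment $[x,Tx]$, every cell meeting $B(z,10r_*(z))$ has radius at most $r_*(z)$. With Proposition 3.1(d), this shows that the cells meeting $B(z,d)$ satisfy
$$
\text{radius}\le r_*(z),\qquad\alpha_i\le Cr_*(z)^{d+2}/m_*,\qquad\text{number of such cells}\le Cr_*(z)^d/m_*. \tag{3.2}
$$

The third property identifies the limit of $\mathcal L$.

**Theorem 3.3.** *There is a constant $\kappa\in(0,\infty)$, depending only on $d$, such that the following holds. Fix $t\in[0,1)$ and a deterministic sequence $\theta^{(n)}$ with $L|\theta^{(n)}-\theta_0|\to0$. Let $h_n\to h$ in $C(\Omega)$, all with zero integral. Then, for the measures $\nu_{\theta^{(n)},t}$,*
$$
\big\|U[h_n]-\kappa^{-1}\Phi[h]\big\|_\infty\to0\quad\text{in probability.}
$$

### 3.3 Proof of Theorem 2.1

Let $F_{\theta,t}(y)=f(Ly)/L$, normalized to have zero integral, and let $F_\theta=F_{\theta,0}$. Proposition 3.1(a) gives $\nabla_\theta F_\theta=-L\,U[\dot p_\theta]$ almost everywhere. By the envelope theorem, near $\theta_0$,
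$$
\nabla M_n(\theta)=-\int F_\theta\,\dot p_\theta,\qquad\nabla^2M_n(\theta)=L\int\dot p_\theta\,U[\dot p_\theta]^T-\int F_\theta\,\nabla_\theta^2p_\theta . \tag{3.3}
$$
In (3.1) we have $\int hU[h]=L^{-d}\mathcal E(u)\ge0$. Together with Proposition 3.1(c), this gives $-CI\preceq\nabla^2M_n\preceq CLI$.

**Step 1: strong convexity of the criterion.** Let $\mathcal B=B(\theta_0,\tau_0/L)$ and
$$
\Lambda=L^{-d}\sum_{z\in\mathbb Z^d\cap\Omega_L}r_*(z)^{2d+2},\qquad\text{so that }\mathbb E\Lambda\le C.
$$
By (3.2), for $t=0$ and all $\theta\in\mathcal B$, we have $\sum_{x_i\in\Omega_L}\alpha_i\le C\Lambda L^d$ and $M_n(\theta)\le C\Lambda/L$.

For a unit vector $b$, let $u$ solve (3.1) with $h=b\cdot\dot p_\theta$, and let $\bar u_i=L\,b\cdot\Phi(x_i/L)$. Then
$$
\mathcal E(\bar u)\le C\Lambda L^d,\qquad L^{-d}\mathcal E(u,\bar u)=\int h\,(b\cdot\Phi)+O(M_n(\theta))=b^THb+O(\Lambda/L).
$$
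When $\Lambda\le cL$, the Cauchy–Schwarz inequality gives $\mathcal E(u)\ge cL^d/\Lambda$. Therefore, in all cases,
$$
\nabla^2M_n\succeq(cL/\Lambda-C)I\quad\text{and}\quad\nabla^2\mathbb EM_n\succeq cLI\qquad\text{on }\mathcal B, \tag{3.4}
$$
where the second bound follows from Jensen's inequality.

**Step 2: localization.** We have $W_1(P_\theta,P)\ge c|\theta-\theta_0|$ on $\Theta$. Near $\theta_0$ this follows by testing against $\Phi$, and elsewhere by compactness. Also $\mathbb EM_n(\theta_0)\le C/L$. By the triangle inequality, $|\hat\theta_n-\theta_0|=O_{\mathbb P}(1/L)$, and every minimizer $\theta_n$ of $\mathbb EM_n$ is within $C/L$ of $\theta_0$.

Theorem 3.2 with $r=\sqrt d\,L$ gives $\|F_{\theta_0}\|_\infty\to0$ in probability. Hence $\mathbb E|\nabla M_n(\theta_0)|\to0$. With probability tending to one, $\nabla M_n(\hat\theta_n)=0$, and integrating the Hessian along $[\theta_0,\hat\theta_n]$ yields
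$$
\frac c\Lambda\min\big\{L|\hat\theta_n-\theta_0|,\tau_0\big\}\le|\nabla M_n(\theta_0)|+C|\hat\theta_n-\theta_0|=o_{\mathbb P}(1).
$$
Thus $L|\hat\theta_n-\theta_0|\to0$ in probability. The same argument gives $L|\theta_n-\theta_0|\to0$, and $\theta_n$ is then unique by (3.4).

**Step 3: linearization of the score.** Let $h_n$ be a component of $\dot p_{\theta_n}$, let $h$ be its limit, and set $\bar U=\Phi[h]/\kappa$. Consider
$$
Z=\frac1L\int F_{\theta_n}h_n-\int\bar U\,dP_n .
$$
Let $U_t=U[h_n]$ be computed for $\nu_{\theta_n,t}$. Proposition 3.1(a) and the symmetry of $\mathcal L$ give, for $0<t<1$,
$$
\frac d{dt}\,\frac1L\int F_{\theta_n,t}\,h_n=\frac1n\big(U_t(X_0)-U_t(X_1)\big).
$$
The potential is continuous at $t=0$ and $t=1$, by compactness and uniqueness. So, if $Z'$ is obtained from $Z$ by replacing $X_1$ with $X_0$,
$$
n^2\,\mathbb E(Z-Z')^2\le4\int_0^1\mathbb E\|U_t-\bar U\|_\infty^2\,dt .
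$$
By Proposition 3.1(c), $\|U_t-\bar U\|_\infty^2\le C\min(t,1-t)^{-2/d}$, which is integrable. Theorem 3.3 and dominated convergence show that the right-hand side tends to zero.

The Efron–Stein inequality $\operatorname{Var}Z\le\frac n2\mathbb E(Z-Z')^2$ now gives $n\operatorname{Var}Z\to0$. Since $\mathbb E\nabla M_n(\theta_n)=0$, we obtain
$$
\frac1L\nabla M_n(\theta_n)=-\frac1\kappa\int\Phi\,d(P_n-P)+o_{\mathbb P}(n^{-1/2}). \tag{3.5}
$$

**Step 4: conclusion.** Step 2, (3.4) and (3.5) imply $\hat\theta_n-\theta_n=O_{\mathbb P}(n^{-1/2})$. Set
$$
G_n(b)=\frac{\sqrt n}L\big(\nabla M_n(\theta_n+b/\sqrt n)-\nabla M_n(\theta_n)\big)=\frac1L\int_0^1\nabla^2M_n(\theta_n+sb/\sqrt n)\,b\,ds .
$$
As $d\ge3$, we have $L/\sqrt n\to0$. By (3.3), Theorem 3.3 and bounded convergence, $G_n(b)\to\kappa^{-1}Hb$ in probability for each $b$. The maps $G_n$ are uniformly Lipschitz, so this convergence is uniform on compact sets. Evaluating at $b=\sqrt n(\hat\theta_n-\theta_n)$ and using (3.5) proves the theorem. ∎

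*Proof of Corollary 2.2.* In case (a), $\mathbb EM_n$ is locally even around $\theta_0$, and its minimizer is unique. In case (b), $\mathbb EF_{\theta_0}$ is constant by translation invariance. Hence $\nabla\mathbb EM_n(\theta_0)=0$, and (3.4) gives $\theta_n=\theta_0$. ∎

## 4 Conclusion and perspectives

The curse of dimensionality affects the value of the criterion (1.1), but not the fluctuations of its minimizer.

We have not determined the exact order of the shift $\theta_n-\theta_0$ in models without symmetry. In particular, we do not claim that $\theta_0$ can replace $\theta_n$ in general. Deciding this seems to require a quantitative form of Theorem 3.3. The dimension $d=2$, where the matching cost has a logarithmic correction, is not covered. Neither are models whose support depends on the parameter.

## A Strong convexity of the dual problem – Proof of Proposition 3.1

### A.1 Polar description of the cells

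Fix $i$, and write $z_j=x_j-x_i$, $D_j=|z_j|$ and $s_j=w_i-w_j$, so that $|s_j|<D_j$. For a unit vector $\omega$ and $r\ge0$,
$$
w_i-r\ge w_j-|r\omega-z_j|\iff2r(\omega\cdot z_j-s_j)\le D_j^2-s_j^2. \tag{A.1}
$$
Hence $A_i=\{x_i+r\omega:0\le r\le R_i(\omega)\}$, where
$$
\frac1{R_i(\omega)}=\max_{j\ne i}\frac{2(\omega\cdot z_j-s_j)}{D_j^2-s_j^2}.
$$
Only finitely many $j$ matter. The map $(z,s)\mapsto(z,s)/(|z|^2-s^2)$ is an involution, so these affine functions of $\omega$ are distinct. The maximizing index is therefore unique for almost every $\omega$. In particular the measures $\mathsf a_{ij}$ of different pairs are mutually singular.

Where the maximizing index is $j$, we have $R_i-|R_i\omega-z_j|=s_j$, and the outer normal is $(\mathbf n_i-\mathbf n_j)/|\mathbf n_i-\mathbf n_j|$. It follows that
$$
\frac{\partial R_i}{\partial s_j}=\frac2{|\mathbf n_i-\mathbf n_j|^2},\qquad R_i^{d-1}\,d\omega=\frac{|\mathbf n_i-\mathbf n_j|}2\,dS. \tag{A.2}
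$$
By dominated convergence on the sphere, $\int_{A_i}\rho$ is a $C^1$ function of the weights, with Jacobian $\mathcal L$. This is the known Hessian formula, see [11]. The same argument shows that $\mathsf a_{ij}$ is weakly continuous in the sites, the weights and $\rho$.

Set $b_{ij}=\int_{A_i\cap A_j}|\mathbf n_i-\mathbf n_j|\,dS$. The Cauchy–Schwarz inequality, (A.2) and Hölder's inequality give
$$
S(A_i\cap A_j)^2\le Ca_{ij}b_{ij},\qquad\sum_jb_{ij}=2\int R_i^{d-1}d\omega\le C|A_i|^{1-1/d}. \tag{A.3}
$$
The second bound holds whatever the shape of the cell.

### A.2 The transport density

On $A_i$, define
$$
\sigma(x_i+r\omega)=r^{1-d}\int_r^{R_i(\omega)}\rho(x_i+s\omega)s^{d-1}ds\ \ge\ c\,(R_i(\omega)-r).
$$
Let $\phi$ be Lipschitz with compact support. Since $\nabla f=-\mathbf n_i$ on $A_i$, integration along the rays gives
$$
\nu(\phi)=\int(\phi\circ T-\phi)\rho=\int\sigma\,\nabla f\cdot\nabla\phi. \tag{A.4}
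$$
As $|\nabla f|=1$, this can be written
$$
2\nu(\phi)+\int\sigma|\nabla\phi|^2=\int\sigma\big(|\nabla(f+\phi)|^2-1\big). \tag{A.5}
$$
Moreover $\int_{A_i}\sigma^{-1/2}\le C\int R_i^{d-1/2}d\omega\le C$. If $|\nabla\phi|\le3$ and a set $B$ meets at most $N$ cells, Hölder's inequality yields
$$
\Big(\int_B|\nabla\phi|\Big)^3\le C\Big(\int_B|\nabla\phi|^{2/3}\Big)^3\le CN^2\int_B\sigma|\nabla\phi|^2. \tag{A.6}
$$
For invariant $\phi$, the same relations hold with all integrals taken over $\Omega_L$ and $N=n+1$.

### A.3 Proof of the four statements

*(b)* The function $v$ has bounded variation, and it jumps only on the boundaries of cells where $v_i>0$. By (A.3), the total variation of $Dv$ in the interior of $\Omega_L$ is at most
$$
C\,\mathcal E(v)^{1/2}\Big(\sum_{x_i\in\Omega_L,\ v_i>0}|A_i|^{1-1/d}\Big)^{1/2}\le C\big(m_*^{-1/d}\,V\,\mathcal E(v)\big)^{1/2}.
$$
Since $v$ vanishes on half of $\Omega_L$, the Sobolev inequality bounds $\|v\|_{d/(d-1)}$ by a constant times this quantity. We conclude with $\int v\le V^{1/d}\|v\|_{d/(d-1)}$.

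*(a)* If $f+\phi$ is another potential, then (A.5) gives $\nabla\phi=0$. Applying (b) to $(u-\operatorname{med}u)_\pm$, where $\operatorname{med}$ is a median, shows that the only invariant functions in the kernel of $\mathcal L$ are the constants. The implicit function theorem therefore applies to the equations $\int_{A_i}\rho=m_i$. By duality, their solutions are optimal weights.

*(c)* The same fact shows that (3.1) has a unique solution. We use Stampacchia's truncation argument in the following form. Let $V(\ell)=|\{u>\ell\}\cap\Omega_L|$ and $\beta>0$. Then
$$
\int_{\Omega_L}(u-\ell)_+\le A\,V(\ell)^{1+\beta}\ \text{ for all }\ell\ge\ell_0\quad\Longrightarrow\quad\max u\le\ell_0+(1+\beta^{-1})A\,V(\ell_0)^\beta. \tag{A.7}
$$
Indeed, the integral $I(\ell)$ on the left satisfies $I'=-V\le-(I/A)^{1/(1+\beta)}$, and it suffices to integrate this inequality.

Take $v=(u-\ell)_+$ with $\ell\ge\operatorname{med}u$. Then $\mathcal E(v)\le\mathcal E(u,v)\le L^{-1}\|h\|_\infty\int v$. By (b), the hypothesis of (A.7) holds with $\beta=2/d$ and $A=Cm_*^{-1/d}\|h\|_\infty/L$. Hence $\max u-\operatorname{med}u\le Cm_*^{-1/d}L\|h\|_\infty$. The same bound for $-u$ proves (c).

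*(d)* Consider two adjacent cells, labelled so that $s_j=w_i-w_j\le0$, and set $\beta=1-s_j^2/D_j^2\in(0,1]$. We have $D_j\le2R$ and $|s_j|\ge(1-\beta)D_j$. For $x_i+r\omega\in A_i$, inequality (A.1) gives $r(1+\omega\cdot z_j/D_j)\le2\beta R$.

So $A_i$ lies within distance $2\sqrt\beta R$ of the line through $x_i$ and $x_j$. It follows that
$$
cm_*\le|A_i|\le CR^d\beta^{(d-1)/2}\le CR^d\beta .
$$
On $A_i\cap A_j$, the law of cosines reads $\beta D_j^2=|x-x_i|\,|x-x_j|\,|\mathbf n_i-\mathbf n_j|^2$. Therefore
$$
a_{ij}|x_i-x_j|^2\le CR^2b_{ij}/\beta\le CR^{d+2}b_{ij}/m_* .
$$
This bound is symmetric in $i$ and $j$. Summing it with (A.3) proves (d). ∎

## B Size of the transport cells – Proof of Theorem 3.2

A *dyadic length* is a number $2^jL$ with $j\in\mathbb Z$. A *dyadic cube* is a cube of dyadic side $\lambda\le L$ with corners in $\lambda\mathbb Z^d$. Almost surely no site lies on the boundary of such a cube. We write $\nu_Q(g)=\int_Qg\,d\nu$, and we let $\mathcal V$ be the family of all $\nu_{\theta,t}$ with $L|\theta-\theta_0|\le1$.

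We use two classical results.

- For any law on $[0,1]^d$ with $d\ge3$, the empirical measure of $N$ draws is at expected $W_1$ distance at most $C_dN^{-1/d}$ from that law [13].
- Let $Z_1,\dots,Z_n$ be iid, and let $Y=\sup_g\sum_i(g(Z_i)-\mathbb Eg(Z_i))$, over a separable class with $|g|\le b$ and $n\mathbb Eg(Z_1)^2\le v$. Talagrand's inequality [21] gives $\mathbb P(|Y-\mathbb EY|\ge s)\le2\exp(-cs^2/(v+b\,\mathbb EY+bs))$.

### B.1 Comparison of two cubes

The next lemma says that the value reached by a test function on one piece of the sample can almost be reached on another piece, after a small change of the function. For a cube $Q$ of side $\lambda$ and $\varepsilon>0$, let $\mathcal G$ be the set of 1-Lipschitz functions on $Q$ bounded by $\lambda/\varepsilon$. Set $q=6d+10$.

**Lemma B.1.** *Let $\varepsilon$ be small enough, and let $Q,Q'$ be dyadic cubes of side $\lambda\in[\varepsilon^{-q},\varepsilon^qL]$. Let $\iota:Q'\to Q$ be an isometry moving points by at most $\lambda/\varepsilon$. On an event of probability at least $1-e^{-\sqrt\lambda}$, the following holds for every $\nu\in\mathcal V$, with $(\mu,\mu')$ equal to either $(\nu,\iota_\#\nu)$ or $(\iota_\#\nu,\nu)$.*

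*(i) For all $g\in\mathcal G$, we have $|\mu_Q(g)|\le C|Q|$.*

*(ii) For all $g,g'\in\mathcal G$ with $\|g-g'\|_\infty\le\varepsilon^3\lambda$, there is a Lipschitz function $\psi$ on $\mathbb R^d$, vanishing outside $Q$, such that*
$$
|\psi|\le2\varepsilon^3\lambda,\qquad|\nabla(g+\psi)|\le1+\varepsilon\ \text{ on }Q,\qquad\mu_Q(g+\psi)\ge\mu'_Q(g')-\varepsilon|Q|.
$$

*Proof.* For $\nu\in\mathcal V$, the measure $\nu-\nu_{\theta_0,0}$ has total variation at most $2+C|Q|/L$ on each of the two cubes. Its integral against a function bounded by $2\lambda/\varepsilon$ is thus $o(\varepsilon)|Q|$ as $\varepsilon\to0$. It suffices to treat $\nu=\nu_{\theta_0,0}$, with error $\varepsilon|Q|/2$ in (ii).

On $Q$, each of $\mu$ and $\mu'$ is then the centered counting measure of $n$ iid points, some of which fall outside $Q$. Let $\tilde\mu$ be the centered counting measure of an independent thinning of these points, with a mean number $m$ of points in $Q$. Conditioning on the number of points and using [13], we get
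$$
\mathbb E\sup_{g\in\mathcal G}|\tilde\mu_Q(g)|\le C\lambda m^{1-1/d}+(\lambda/\varepsilon)m^{1/2}. \tag{B.1}
$$
This is always at most $C|Q|$. It is $o(\varepsilon)|Q|$ when $m\le C\varepsilon^2|Q|$, because $d\ge3$.

By the usual entropy bound for Lipschitz functions, $\mathcal G$ can be partitioned into at most $\exp(C\varepsilon^{-3d})$ classes $\mathcal K$ of uniform diameter at most $\varepsilon^3\lambda$. Since $p$ is Lipschitz, the intensities of the two point processes differ by at most $C\lambda/(\varepsilon L)\le\varepsilon^2$. Thinning both to the smaller intensity gives two processes with the same law. Applying (B.1) to the discarded points, we obtain
$$
\Big|\mathbb E\sup_{\mathcal K}\mu_Q-\mathbb E\sup_{\mathcal K}\mu'_Q\Big|=o(\varepsilon)|Q|
$$
uniformly over the classes. Let $E$ be the set of points of $Q$ within distance $2\varepsilon^2\lambda$ of $\partial Q$. By (B.1) again, $\mathbb E\sup_{\mathcal G}|\mu_E|=o(\varepsilon)|Q|$, and likewise for $\mu'$.

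By Talagrand's inequality, each of these suprema, as well as the one in (i), is within $\varepsilon|Q|/100$ of its mean except with probability $2\exp(-c\varepsilon^4\lambda^{d-2})$. Since $\varepsilon^4\lambda\ge\varepsilon^{-3d-1}\sqrt\lambda$, all these bounds hold together with probability at least $1-e^{-\sqrt\lambda}$. This proves (i).

For (ii), choose $g''$ in the class of $g'$ such that $\mu_Q(g'')\ge\mu'_Q(g')-\varepsilon|Q|/4$. Set
$$
\zeta=\min\big\{1,\operatorname{dist}(\cdot,Q^c)/(2\varepsilon^2\lambda)\big\},\qquad\psi=\zeta\,(g''-g).
$$
The first two claims follow from $|g''-g|\le2\varepsilon^3\lambda$ and $g+\psi=\zeta g''+(1-\zeta)g$. The function $g''-g-\psi$ belongs to $3\mathcal G$ and vanishes on $Q\setminus E$. Its integral against $\mu$ is therefore at most $\varepsilon|Q|/4$, which gives the third claim. ∎

### B.2 The largest scale

**Lemma B.2.** *There is a sequence $\varepsilon_n\to0$ such that, with probability at least $1-\exp(-L^{1/4})$, the potential of every $\nu_{\theta,t}\in\mathcal V$ has oscillation at most $CL(\varepsilon_n+\tau)^{1/(3d+3)}$, where $\tau=L|\theta-\theta_0|$.*

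*Proof.* Fix a small $\varepsilon>0$ and an integer $j_0$ with $2^{-j_0}\le\varepsilon^q$. Call a cube of side $\lambda$ *flat* for $f$ if, on this cube, $f$ is at uniform distance less than $\varepsilon^3\lambda/4$ from an affine function.

By Rademacher's theorem, every 1-Lipschitz function on $[0,1]^d$ has a level $j\ge j_0$ at which a proportion at least $1-\varepsilon$ of the grid cubes of side $2^{-j}$ are flat. For fixed $j$, this property is open in the uniform norm. By the Arzelà–Ascoli theorem, one can always take $j\le j_1(\varepsilon)$.

Let $\nu=\nu_{\theta_0,0}$. Consider all the dyadic cubes $Q\subset\Omega_L$ of side $2^{-j}L$ with $j_0\le j\le j_1$. Suppose that, for each of them, $|\nu(Q)|\le L^{d-5/4}$ and Lemma B.1 holds with $\iota$ the central symmetry of $Q$. By that lemma and Hoeffding's inequality, this fails with probability at most $C_\varepsilon\exp(-c_\varepsilon\sqrt L)$.

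Let $f$ be the potential of $\nu$ with $f(0)=0$, and choose a level $j$ as above for it. Let $f_Q$ be its value at the center of $Q$. On a flat cube, Lemma B.1(ii) applies to $g=f_Q-f$ and $g'=f\circ\iota-f_Q$. It provides a $(2+\varepsilon)$-Lipschitz function $\psi_Q$ such that
$$
\nu(\psi_Q)\ge2\nu_Q(f-f_Q)-\varepsilon|Q|.
$$
Let $g_0$ be the invariant extension of $(2+\varepsilon)^{-1}\sum_{Q\text{ flat}}\psi_Q$. It is 1-Lipschitz, and $|g_0|\le\varepsilon L$. On every cube $|\nu_Q(f-f_Q)|\le C|Q|$ by (i), and $\sum_Q|f_Q\,\nu(Q)|\le C_\varepsilon L^{d-1/4}$. Hence, for $n$ large,
$$
\nu_{\Omega_L}(f-g_0)\le C\varepsilon L^d.
$$

Now let $f'$ be the potential of $\nu'=\nu_{\theta,t}\in\mathcal V$. On $\Omega_L$, the measure $\nu'-\nu$ has mass zero and total variation at most $2+C\tau L^{d-1}$. Since $f$ is optimal for $\nu$, we obtain $\nu'_{\Omega_L}(f'-g_0)\le C(\varepsilon+\tau)L^d$. By (A.5) and (A.6) with $\phi=g_0-f'$,
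$$
\int_{\Omega_L}|\nabla\phi|\le C(\varepsilon+\tau)^{1/3}L^d .
$$
As $\phi$ is 2-Lipschitz, the Poincaré inequality gives $(\operatorname{osc}\phi)^{d+1}\le CL\int_{\Omega_L}|\nabla\phi|$. It remains to let $\varepsilon=\varepsilon_n$ tend to zero slowly enough. ∎

### B.3 From one scale to the next

**Lemma B.3.** *Let $\eta$ be a small enough power of two, and let $r\in[1,L]$ be a dyadic length. Set*
$$
K=\eta^{-7d},\qquad\varepsilon=K^{-d-1},\qquad\lambda=\eta r.
$$
*Let $\nu\in\mathcal V$ have potential $f$, and let $B^*=B(x_0,10Kr)$. Assume that the conclusions of Lemma B.1 hold for all dyadic cubes $Q\subset B^*$ of side $\lambda$ and all translations by vectors $e\in\lambda\mathbb Z^d$ with $|e|\le r$. Assume also that, for some $s\in[0,1/2]$,*
$$
|f(x)-f(y)|\le2sr\qquad\text{for }x,y\in B^*,\ |x-y|\le2r. \tag{B.2}
$$
*Then $f(y)-f(x_0)\le(s+C\eta)r$ whenever $|y-x_0|\le r$.*

*Proof.* To lighten notation, take $x_0=0$ and $f(0)=0$.

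**Step 1: local bounds.** We claim that, for $|x|\le5Kr$,
$$
B(x,2r)\text{ meets at most }Cr^d\text{ cells},\qquad\int_{B(x,2r)}\sigma\le Cr^d. \tag{B.3}
$$
By (B.2), these cells have radius at most $2r$. All but a bounded number of them have mass one, which gives the first bound.

For the second, (B.2) implies $|f(y)-f(y')|\le r+|y-y'|/2$ on $B^*$. Thus $\bar f=\inf_{y\in B^*}(f(y)+|\cdot-y|/2)$ is $\frac12$-Lipschitz, and $f-r\le\bar f\le f$ on $B^*$. On $B^*$, set
$$
\tilde f=\min\big\{f,\ \bar f+\tfrac12\operatorname{dist}(\cdot,B(x,2r))\big\}.
$$
This function is 1-Lipschitz. It equals $\bar f$ on $B(x,2r)$ and $f$ outside $B(x,4r)$. By (A.4) and Lemma B.1(i),
$$
\frac12\int_{B(x,2r)}\sigma\le\int\sigma(1-\nabla f\cdot\nabla\tilde f)=\nu(f-\tilde f)\le Cr^d .
$$

**Step 2: an energy inequality.** Fix $e\in\lambda\mathbb Z^d$ with $|e|\le r$. Let $f^e=f(\cdot+e)$, and let $\nu^e$ and $\sigma^e$ be the corresponding translates of $\nu$ and $\sigma$. Let $W$ be the union of the dyadic cubes of side $\lambda$ that meet $B_{3Kr}$. All the functions below are bounded on $W$ by $CKr\le\lambda/\varepsilon$.

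Apply Lemma B.1(ii) to $f^e$ on each of these cubes. We get a function $g$, equal to $f^e$ outside $W$, such that
$$
|g-f^e|\le\lambda,\qquad|\nabla g|\le1+\varepsilon,\qquad\nu_W(g)\ge\nu^e_W(f^e)-\varepsilon|W|.
$$
For integers $l\ge1$, set
$$
\phi_l(x)=\big(g(x)-f(x)-|x|/K-sr-l\lambda\big)_+ .
$$
This function is 3-Lipschitz and vanishes outside $B_{Kr}$. Let $S_l$ be the union of the dyadic cubes of side $r$ that meet $\{\phi_l>0\}$, and let $N_l$ be their number. We have $N_1\le CK^d$.

The gradient of $g-\phi_l$ is bounded by $1+1/K$ on $S_l$ and by $1+\varepsilon$ elsewhere. On each cube of $W$, we divide $g-\phi_l$ by this bound, apply Lemma B.1(ii) in the opposite direction, and multiply back. This gives a function $\tilde g$, equal to $f^e$ outside $W$, such that
$$
|\nabla\tilde g|^2-1\le C\varepsilon\mathbf 1_W+CK^{-1}\mathbf 1_{S_l},\qquad\nu^e_W(\tilde g)\ge\nu_W(g-\phi_l)-2\varepsilon|W|.
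$$
Using (A.5) for $f^e$, together with (B.3) and $\varepsilon K^d=1/K$, we obtain
$$
-\nu(\phi_l)\le\nu^e(\tilde g-f^e)+3\varepsilon|W|\le Cr^d(1+N_l)/K .
$$
Since $|\nabla(f+\phi_l)|\le1+2K^{-1}\mathbf 1_{S_l}$, identity (A.5) for $f$ now gives
$$
\int\sigma|\nabla\phi_l|^2\le Cr^d(1+N_l)/K. \tag{B.4}
$$

**Step 3: iteration over the levels.** Suppose that $\phi_{l+1}(x)>0$. Then $\phi_l(x)>\lambda$ and $f(x+e)-f(x)>sr$. By (B.2), $f(x+2e)-f(x+e)<sr$, so that $\phi_l(x+e)=0$.

Integrating along the segments parallel to $[x,x+e]$ at distance at most $\lambda/12$ from it, we find $\int_{B(x,2r)}|\nabla\phi_l|\ge c\lambda^d$. By (A.6) and (B.3),
$$
\int_{B(x,2r)}\sigma|\nabla\phi_l|^2\ge c\,\eta^{3d}r^d .
$$
Choose one such point $x$ in each cube of $S_{l+1}$. The corresponding balls have bounded overlap, so (B.4) gives, for $\eta$ small,
$$
N_{l+1}\le C\eta^{4d}(1+N_l)\le\tfrac12K^{-1/2}(1+N_l).
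$$
As long as the integer $N_l$ is nonzero, it is thus divided by at least $K^{1/2}$ at each step. Hence $N_{2d+2}=0$.

In particular $\phi_{2d+2}(0)=0$, which gives $f(e)\le sr+(2d+3)\lambda$. Every $y$ with $|y|\le r$ is within $\sqrt d\,\lambda$ of an admissible vector $e$, and the lemma follows. ∎

### B.4 End of the proof

For a dyadic length $r$, let $\eta(r)$ be the largest power of two not exceeding $\max(1/r,r/L)^\beta$. Fix $\beta>0$ small, and then $r_0$ large. For $r_0\le r\le L/r_0$, the number $\eta(r)$ is small enough for Lemma B.3, and the associated parameters satisfy
$$
\varepsilon^{-q}\le\lambda\le\varepsilon^qL,\qquad\lambda\ge r^{2/3},\qquad10Kr\le3r^2 .
$$
Call such an $r$ *bad at $z$* if the event of Lemma B.1 fails for some dyadic cube $Q\subset B(z,4r^2)$ of side $\lambda$ and some translation $e\in\lambda\mathbb Z^d$ with $|e|\le r$. This has probability at most $Cr^{3d}\exp(-r^{1/3})$.

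Let $r_*(z)$ be the maximum of a large constant $r_1\geq r_0$ and twice the largest bad length. If the event of Lemma B.2 fails, set instead $r_*(z)=\max(r_1,L^2)$. The tail bound follows. In the second case the slope bound is immediate, since $\operatorname{osc}f\le\sqrt d\,L\le\sqrt{dr}$.

In the first case, $\operatorname{osc}f\le\vartheta^2L$, where $\vartheta^2=C(\varepsilon_n+\tau)^{1/(3d+3)}$. Thus $|f(x)-f(y)|\le\vartheta r$ for all $r\ge\vartheta L$. We now go down through the dyadic lengths $r\in[r_*(z),\vartheta L)$, applying Lemma B.3 at every $x_0\in B(z,r^2)$. For $x,y\in B(z,r^2)$ with $|x-y|\le r$, this gives
$$
\frac{|f(x)-f(y)|}r\le\vartheta+C\sum_{\substack{r'\text{ dyadic}\\ r\le r'<\vartheta L}}\eta(r')\le C(\vartheta^\beta+r^{-\beta}).
$$
If $\tau_0$ is small and $n$, $r_1$ are large, then $\vartheta\le1/r_0$ and the right-hand side stays below $1/4$. This justifies the induction. Rounding an arbitrary $r$ up to a dyadic length costs a factor two. The theorem follows with $a$ small and $\delta_n=\varepsilon_n^a$. ∎

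## C Homogenization of the conductances – Proof of Theorem 3.3

### C.1 The stationary problem

A *stationary potential of intensity $\gamma$* is a random pair $(\Pi,f)$ with translation invariant law, where $f$ is taken modulo constants, such that:

- $\Pi=\{x_i\}$ is a Poisson process of intensity $\gamma$ on $\mathbb R^d$;
- $f$ is 1-Lipschitz, and $f(x)=o(|x|)$ at infinity;
- the cells $A_i=\{x:f(x_i)-f(x)=|x-x_i|\}$ cover $\mathbb R^d$ and have volume $1/\gamma$;
- the associated map $T$ satisfies $\mathbb E|T(0)|<\infty$.

The growth condition implies $|Tx-x|=o(|x|)$. The cells are thus bounded and locally finite, and Section A.1 applies with $\rho=\gamma$. The next lemma is a dual counterpart of the uniqueness theorem in [19].

**Lemma C.1.** *For each $\gamma$, there is at most one law of a stationary potential. Under it, $f$ is a measurable function of $\Pi$.*

*Proof.* Take two stationary potentials $f$ and $f'$, conditionally independent given $\Pi$, with maps $T$ and $T'$. The triple is stationary, and it suffices to show that $v=f'-f$ is constant. Since both functions are 1-Lipschitz,
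$$
v(Tx)\le v(x)\le v(T'x).
$$
Let $\zeta=(1-|\cdot|/R)_+$. The functions $(\zeta v)\circ T$ and $(\zeta v)\circ T'$ have the same integral. So, for $R$ large,
$$
\int\zeta(T'x)\big(v(T'x)-v(Tx)\big)dx=\int\big(\zeta(Tx)-\zeta(T'x)\big)v(Tx)\,dx\le\frac{\sup_{B_{3R}}|v|}R\int_{B_{2R}}|T-T'|.
$$
The right-hand side is almost surely $o(R^d)$, by the ergodic theorem and the growth condition. On the left, the integrand is nonnegative and $\zeta\circ T'\ge1/4$ on $B_{R/2}$. The ergodic theorem then shows that $v\circ T'=v\circ T$ almost everywhere.

Thus $v=v\circ T$ takes countably many values outside a null set. Being Lipschitz, it is constant. ∎

For a function $v$ on the sites, let $Dv$ be the distributional gradient of $v\circ T$. Define its flux by
$$
Jv=\sum_{\{i,j\}}(v_i-v_j)(x_i-x_j)\,\mathsf a_{ij}.
$$

**Lemma C.2.** *There is $\kappa\in\mathbb R$, depending only on $d$, with the following property. Let $(\Pi,f,v)$ be stationary, where $(\Pi,f)$ is a stationary potential of intensity $\gamma$ and $v$ is taken modulo constants. Assume that $\mathcal Lv=0$, and that $|Dv|$ and $|Jv|$ have finite intensity. Then*
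$$
\mathbb E\,Jv=\kappa\,\gamma^{1-1/d}\,\mathbb E\,Dv .
$$

*Proof.* Dilating space by $\gamma^{-1/d}$ multiplies the conductances by $\gamma^{1/d}$. It multiplies the intensity of $Jv$ by $\gamma$, and that of $Dv$ by $\gamma^{1/d}$. So we may take $\gamma=1$.

Normalize $v$ by $\int_{B_1}v=0$. By the Poincaré inequality, $\mathbb E\int_{B_R}|v|<\infty$ for all $R$. By Lemma C.1, replacing $v$ with $\mathbb E[v\mid\Pi]$ preserves the hypotheses and both expectations. We may thus assume that $v$ is a function of $\Pi$, which makes the triple ergodic.

Such functions $v$ form a vector space. The pairs of intensities of $(Dv,Jv)$ therefore form a linear subspace of $\mathbb R^d\times\mathbb R^d$, invariant under the orthogonal group. It suffices to prove that $\mathbb EDv=0$ implies $Jv=0$. Indeed, the subspace is then either $\{0\}$ or the graph of a matrix commuting with all orthogonal maps, and such a matrix is scalar.

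Assume that $\mathbb EDv=0$, and let $c_R$ be the mean of $v$ on $B_R$. By the ergodic theorem, the functions $(v(R\,\cdot)-c_R)/R$ are almost surely bounded in $BV(B_1)$, and their gradients tend weakly to zero. By compactness, they tend to zero in $L^1(B_1)$.

Fix $\delta>0$, and let $\hat v$ be $v-c_R$ truncated at $\pm\delta R$. Since the cells have volume one, only $o(R^d)$ sites of $B_{R/2}$ are truncated. Testing $\mathcal Lv=0$ against $\zeta_i\hat v_i$, with $\zeta_i=(1-|x_i|/R)_+$, gives for $R$ large
$$
\sum_{\{i,j\}}\frac{\zeta_i+\zeta_j}2\,a_{ij}(v_i-v_j)(\hat v_i-\hat v_j)\le\delta\,|Jv|(B_{2R})\le C_v\,\delta R^d .
$$
All the terms on the left are nonnegative.

Suppose that $Jv\ne0$ with positive probability. Then, for some $N$, there is a positive density of pairs with $a_{ij}(v_i-v_j)^2\ge1/N$ whose two sites have at most $N$ neighbors each. Only $o(R^d)$ of these pairs in $B_{R/2}$ contain a truncated site. The left-hand side is then at least $c_vR^d$ for $R$ large, with $c_v>0$ independent of $\delta$. This is a contradiction for small $\delta$. ∎

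### C.2 Convergence in $L^1$

From now on, constants may also depend on $t$ and $h$. By Proposition 3.1(c), we may assume that $h_n=h\ne0$. Let $u$ and $U_n=U[h]$ be given by (3.1).

We have $\|U_n\|_\infty\le C$ and $\mathcal E(u)=L^d\int hU_n\le CL^d$. By (A.3), the sequence $U_n$ is bounded in $BV(\Omega)$, hence tight in $L^1(\Omega)$.

**Step 1: the local limit.** Let $Y$ be uniform on $\Omega$ and independent of the sample. Let $\Pi_n$, $f_n$ and $v_n$ be the sites, the potential and the function $u$ seen from the point $LY$. We normalize them by $f_n(0)=0$ and $\int_{B_1}v_n=0$.

Let $\mathsf e_n=\sum_{\{i,j\}}(u_i-u_j)^2\mathsf a_{ij}(B(LY,1))$, so that $\mathbb E\mathsf e_n\le C$. Let $r_*$ be the radius of Theorem 3.2 at the lattice point nearest to $LY$. By (3.2), (A.3) and the Cauchy–Schwarz inequality,
$$
|Dv_n|(B_1)+|Jv_n|(B_1)\le Cr_*^{\,d+1}\,\mathsf e_n^{1/2}. \tag{C.1}
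$$
The right-hand side is bounded in $L^{3/2}(\mathbb P)$, even after multiplication by $r_*$. The same holds on any fixed ball.

It follows that $(Y,U_n,\Pi_n,f_n,v_n)$ is tight. Here the last three coordinates carry the vague, locally uniform and $L^1_{\rm loc}$ topologies respectively. Let $(Y,U,\Pi,f,v)$ be a subsequential limit in law. It has the following properties.

- The variables $Y$ and $U$ are independent. Given $Y$, the process $\Pi$ is Poisson with intensity $p(Y)$.
- Given $(Y,U)$, the triple $(\Pi,f,v)$ is stationary. Indeed, replacing $Y$ with $Y+z/L$ translates this triple, moves $Y$ by $o(1)$, and changes the law of $Y$ by $o(1)$ in total variation.
- Given $(Y,U)$, the process $\Pi$ is still Poisson with intensity $p(Y)$. Indeed, this law is ergodic, so it is not a nontrivial mixture of stationary laws.
- Almost surely $f(x)=O(|x|^{1-a})$ at infinity. This follows from Theorem 3.2, in which $\tau\to0$ and $\delta_n\to0$, and the Borel–Cantelli lemma.

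By Skorokhod's theorem, we may assume that the convergence is almost sure. Along a further subsequence, the sites coming from $X_0$ and $X_1$ escape to infinity.

For each fixed ball, the segments $[x,T_nx]$ that meet it have bounded length as $n\to\infty$. Otherwise $f$ would have slope one along a half-line, which its growth forbids. So only finitely many sites matter locally, and the cells converge. The limit cells cover $\mathbb R^d$ and have volume $1/p(Y)$.

The function $v$ is therefore constant on these cells, and the values of $v_n$ at the sites converge. By Section A.1, the measures $\mathsf a_{ij}$ converge too. Hence $Dv_n\to Dv$ and $Jv_n\to Jv$ vaguely. Since $\mathcal Lu=O(1/L)$, we also have $\mathcal Lv=0$.

Fatou's lemma, (3.2) and (C.1) give the required integrability of $|T(0)|$, $|Dv|$ and $|Jv|$. Lemma C.2 thus applies conditionally on $(Y,U)$. If $\xi(Y,U)$ and $\bar J(Y,U)$ denote the conditional intensities of $Dv$ and $Jv$, then
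$$
\bar J(Y,U)=\kappa\,p(Y)^{1-1/d}\,\xi(Y,U). \tag{C.2}
$$

**Step 2: the limit equation.** Let $\chi$ be a smooth radial probability density supported in $B_1$, and let $\Psi$ be bounded and continuous on $L^1(\Omega)$. Let $G$ be a smooth vector field on $\Omega$, supported away from the boundary in the case of the cube. Integration by parts gives
$$
\mathbb E\big[\Psi(U_n)\,G(Y)\cdot Dv_n(\chi)\big]=-\mathbb E\Big[\Psi(U_n)\int U_n\operatorname{div}G\Big]+o(1).
$$
Next let $\zeta$ be a function on $\Omega$ whose invariant extension is smooth. For $x$ within distance one of $A_i\cap A_j$, Taylor's formula gives
$$
L\zeta(x_i/L)-L\zeta(x_j/L)=(x_i-x_j)\cdot\nabla\zeta(x/L)+O(|x_i-x_j|\,r_*/L),
$$
with $r_*$ taken at the lattice point nearest to $x$. Testing (3.1) against $L\zeta(x_i/L)$ and using (3.2) and (C.1), we obtain
$$
\mathbb E\big[\Psi(U_n)\,\nabla\zeta(Y)\cdot Jv_n(\chi)\big]=\mathbb E[\Psi(U_n)]\int h\zeta+o(1).
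$$
By (C.1), we can pass to the limit in both identities. Since $\Psi$ is arbitrary, the first shows that almost surely $U\in W^{1,1}(\Omega)$, with $\nabla U=\xi(\cdot,U)$. The second, combined with (C.2), shows that almost surely
$$
\kappa\int p^{1-1/d}\,\nabla U\cdot\nabla\zeta=\int h\zeta\qquad\text{for all such }\zeta .
$$
By density, we can take $\zeta=\Phi[h']$ for any continuous $h'$ with zero integral. This gives
$$
\kappa\int Uh'=\int h\,\Phi[h']=\int\Phi[h]\,h',
$$
so that $\kappa U=\Phi[h]$. Now $\int h\,\Phi[h]>0$, while $\int hU\ge0$ because $\int hU_n\ge0$. Hence $\kappa>0$.

Every subsequential limit equals $\bar U=\Phi[h]/\kappa$. Therefore $U_n\to\bar U$ in $L^1(\Omega)$ in probability.

### C.3 Uniform convergence

Let $\bar u_i=L\bar U(x_i/L)$ and $V(\ell)=|\{u-\bar u>\ell\}\cap\Omega_L|$. By (3.2), the largest radius of a cell is $o_{\mathbb P}(L)$, and
$$
\Lambda':=\Big(L^{-d}\sum_{x_i\in\Omega_L}(1+\alpha_i)^d\Big)^{1/d}=O_{\mathbb P}(1).
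$$
Fix $\delta>0$. By Section C.2, $V(\delta L)=o_{\mathbb P}(L^d)$.

Let $v=(u-\bar u-\ell)_+$ with $\ell\ge\delta L$. Since $v\le CL$ and $|\bar u_i-\bar u_j|\le C|x_i-x_j|$,
$$
\mathcal E(v)\le\mathcal E(u,v)-\mathcal E(\bar u,v)\le CV(\ell)+C\,\mathcal E(v)^{1/2}\Big(\sum_{x_i\in\Omega_L,\ v_i>0}\alpha_i\Big)^{1/2}.
$$
The last sum has at most $CV(\ell)$ terms. Hölder's inequality therefore gives $\mathcal E(v)\le C\Lambda'L\,V(\ell)^{1-1/d}$. On the event $V(\delta L)\le L^d/2$, Proposition 3.1(b) yields
$$
\int_{\Omega_L}v\le C(\Lambda'L)^{1/2}\,V(\ell)^{1+1/(2d)}.
$$
By (A.7),
$$
\max(u-\bar u)\le\delta L+C(\Lambda'L)^{1/2}\,V(\delta L)^{1/(2d)}=\delta L+o_{\mathbb P}(L).
$$
The same argument applies to $\bar u-u$. Since $\delta$ is arbitrary and the cells have radius $o_{\mathbb P}(L)$, we conclude that $\|U_n-\bar U\|_\infty\to0$ in probability. ∎

## References

[1] D. Aldous and J. M. Steele. The objective method: probabilistic combinatorial optimization and local weak convergence. In *Probability on Discrete Structures*, Springer, 2004.

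[2] L. Ambrosio, F. Stra and D. Trevisan. A PDE approach to a 2-dimensional matching problem. *Probab. Theory Related Fields*, 173, 2019.

[3] M. Arjovsky, S. Chintala and L. Bottou. Wasserstein generative adversarial networks. *ICML*, 2017.

[4] S. N. Armstrong and C. K. Smart. Quantitative stochastic homogenization of convex integral functionals. *Ann. Sci. Éc. Norm. Supér.*, 49, 2016.

[5] F. Bassetti, A. Bodini and E. Regazzini. On minimum Kantorovich distance estimators. *Statist. Probab. Lett.*, 76, 2006.

[6] F. Bassetti and E. Regazzini. Asymptotic properties and robustness of minimum dissimilarity estimators of location-scale parameters. *Theory Probab. Appl.*, 50, 2006.

[7] E. Bernton, P. E. Jacob, M. Gerber and C. P. Robert. On parameter estimation with the Wasserstein distance. *Inf. Inference*, 8, 2019. arXiv:1701.05146.

[8] J. Bigot, E. Cazelles and N. Papadakis. Data-driven regularization of Wasserstein barycenters with an application to multivariate density registration. *Inf. Inference*, 8, 2019.

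[9] S. Caracciolo, C. Lucibello, G. Parisi and G. Sicuro. Scaling hypothesis for the Euclidean bipartite matching problem. *Phys. Rev. E*, 90, 2014.

[10] E. del Barrio and J.-M. Loubes. Central limit theorems for empirical transportation cost in general dimension. *Ann. Probab.*, 47, 2019.

[11] L. Dieci and D. Omarov. Solving semi-discrete optimal transport problems: star shapedeness and Newton's method. arXiv:2310.07489, 2023.

[12] S. Feng and G. Mordant. Fluctuations of the quadratic matching cost on the flat torus: dimensions two, three and four. arXiv:2609.26597, 2026. See also S. Feng, arXiv:2610.14304, 2026, for dimensions five and higher.

[13] N. Fournier and A. Guillin. On the rate of convergence in Wasserstein distance of the empirical measure. *Probab. Theory Related Fields*, 162, 2015.

[14] N. García Trillos, A. Q. Jaffe and B. Sen. Wasserstein–Cramér–Rao theory of unbiased estimation. arXiv:2511.07414, 2025.

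[15] Z. Goldfeld, K. Greenewald and K. Kato. Asymptotic guarantees for generative modeling based on the smooth Wasserstein distance. *NeurIPS*, 2020.

[16] M. Goldman and M. Huesmann. A fluctuation result for the displacement in the optimal matching problem. *Ann. Probab.*, 50, 2022.

[17] A. González-Sanz, G. Mordant and S. Sheng. Empirical optimal transport potentials: fast rates and a functional central limit theorem. arXiv:2608.00649, 2026. See also H. Kono, Central limit theorems for optimal transport functionals, arXiv:2610.27857, 2026.

[18] M. Goldman, L. Koch and D. Trevisan. Large-scale regularity theory for optimal $p$-transport maps and application to concentration in the matching problem. arXiv:2611.25660, 2026.

[19] M. Huesmann and K.-T. Sturm. Optimal transport from Lebesgue to Poisson. *Ann. Probab.*, 41, 2013.

[20] J. Kitagawa, Q. Mérigot and B. Thibert. Convergence of a Newton algorithm for semi-discrete optimal transport. *J. Eur. Math. Soc.*, 21, 2019.

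[21] T. Klein and E. Rio. Concentration around the mean for maxima of empirical processes. *Ann. Probab.*, 33, 2005.

[22] K. Nadjahi, A. Durmus, U. Şimşekli and R. Badeau. Asymptotic guarantees for learning generative models with the sliced-Wasserstein distance. *NeurIPS*, 2019.

[23] D. Pollard. The minimum distance method of testing. *Metrika*, 27, 1980.

[24] S. Shalev-Shwartz, O. Shamir, N. Srebro and K. Sridharan. Stochastic convex optimization. *COLT*, 2009.
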